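\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}

\begin{document}

\title{On an Approximation Theorem of Harman}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Dirichlet's approximation theorem has no analogue for prime
denominators, even after allowing for the density of the primes: there are
irrational numbers $\alpha$ with $p\|p\alpha\|/\log p\to\infty$. More
precisely, the bound $\|p\alpha\|\geq p^{-1}\log p\,(\log\log p)^{2-o(1)}$
holds for a set of $\alpha$ of Hausdorff dimension at least $1/2$. The
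previous bound, due to Harman (1995), was of order $\log p/(p\log\log p)$.
The proof rests on a construction of binary linear forms that take no large
prime value at the lattice points under a hyperbola.
\end{abstract}

\maketitle

\section{Introduction}

This article has three aims. The first is to decide whether an irrational
number $\alpha$ can be badly approximable by fractions with prime denominator,
in the sense that $\|p\alpha\|$ stays above a constant multiple of
$(\log p)/p$. The second is to show that this threshold can even be exceeded by
an unbounded factor, on a set of positive Hausdorff dimension. The third is a
sieve result for binary linear forms, from which the other two follow.

We begin with the notation. The letters $p$ and $\ell$ always denote primes,
$\|\cdot\|$ is the distance to the nearest integer, and $\log_k$ is the
$k$-fold iterated logarithm. Constants implied by $\ll$, $\gg$ and $O$ are
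absolute unless a subscript says otherwise. For large $x$ we put
\[
f(x):=\frac{x(\log x)^2\log_3x}{(\log_2x)^3}.
\]

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For
$0<\eta\leq1/4$, the set of $\alpha\in(0,1)$ that have irrationality exponent
$2+\eta$ and satisfy
\begin{equation}\label{eq:main}
\liminf_{p\to\infty}\frac{p\|p\alpha\|}{f(\log p)}\geq c\eta^2
\end{equation}
has Hausdorff dimension at least $(1-2\eta)/(2(1+\eta)^2)$. In particular, the
irrational numbers $\alpha$ for which
\[
\|p\alpha\|\gg_\alpha
\frac{\log p}{p}\cdot\frac{(\log_2p)^2\log_4p}{(\log_3p)^3}
\]
holds for all large $p$ form a set of Hausdorff dimension at least $1/2$.
\end{thm}

Let us recall the background. Vinogradov proved that for every irrational
$\alpha$ and every $\tau<1/5$ there are infinitely many primes with
$\|p\alpha\|<p^{-\tau}$. After work of Vaughan \cite{Vaughan}, Harman
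\cite{Harman83}, Heath-Brown and Jia \cite{HBJ}, and others, Matom\"aki
\cite{Matomaki} extended this to all $\tau<1/3$. Every $\tau<1$ is expected to
be admissible. For almost every $\alpha$ even $\|p\alpha\|<1/p$ has infinitely
many solutions, by a theorem of Duffin and Schaeffer \cite{DS}.

Let $p_n$ be the $n$-th prime. The exact counterpart of Dirichlet's theorem
would state that $\liminf n\|p_n\alpha\|$ is finite for every irrational
$\alpha$. Equivalently,
\begin{equation}\label{eq:Dirichlet}
\|p\alpha\|\ll_\alpha\frac{\log p}{p}
\end{equation}
would hold for infinitely many $p$. In 1995, Harman \cite{Harman95} constructed
uncountably many $\alpha$ such that
\begin{equation}\label{eq:Harman}
\|p\alpha\|\gg\frac{\log p}{p\log_2p}
\end{equation}
for all large $p$, and we know of no later improvement. This leaves open whether
\eqref{eq:Dirichlet} always has infinitely many solutions.
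Theorem~\ref{thm:main} gains a factor $(\log_2p)^{3-o(1)}$ over
\eqref{eq:Harman}, and together with the prime number theorem it answers the
question in the negative.

\begin{cor}
The set of irrational $\alpha$ with $n\|p_n\alpha\|\to\infty$ has Hausdorff
dimension at least $1/2$.
\end{cor}

We build $\alpha$ one partial quotient at a time. Each step is supplied by our
second theorem.

\begin{thm}\label{thm:forms}
There are absolute constants $c_0,x_0>0$ with the following property. Let
$x\geq x_0$, and let $q,q'$ be coprime positive integers. Suppose that
$q\leq x^x$ and that $q$ has no prime factor $\leq x$. Then every real interval
of length $e^{4x}$ contains an integer $a$ such that $q^*:=aq+q'$ satisfies:
\begin{enumerate}
\item[(i)] $q^*$ has no prime factor $\leq2x$;
\item[(ii)] whenever $i,j$ are coprime integers with $i\neq0$ and
$|ij|\leq c_0f(x)$, the number $iq^*+jq$ is divisible by a prime $\leq e^x$.
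\end{enumerate}
\end{thm}

The main point is geometric. If $n\|n\alpha\|\leq L$, then $n=iq^*+jq$ with
$|ij|\ll L$, where $q,q^*$ are the denominators of two consecutive convergents
of $\alpha$. There are about $L\log L$ coprime pairs $(i,j)$ in this region, so
treating them one by one leads to a bound of the order \eqref{eq:Harman}. We
make $q^*$ congruent to $q$ modulo most small primes instead. Then $n$ inherits
the small prime factors of $i+j$. The lines on which $i+j$ is constant are
transversal to both cusps of the hyperbola; for example, the exceptional lines
$i+j=\pm1$ carry only $O(\sqrt L)$ of the pairs.

We combine this with two tools from the study of long gaps between primes. One
is the sieve of Erd\H{o}s \cite{Erdos} and Rankin \cite{Rankin}. The other is
the weight construction of the recent preprint \cite{OpenAI}, which produces
gaps below $X$ of size $\gg f(\log X)\log_3X$.

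We do not claim that $f$ is the true order in Theorem~\ref{thm:main}. The pairs
$(1,j)$ show that Theorem~\ref{thm:forms} produces about $2c_0f(x)$ consecutive
terms of a reduced arithmetic progression that all have a prime factor
$\leq e^x$. Improving it substantially is therefore a problem of the same kind
as improving the known long gaps between primes. The numbers we construct have
partial quotients tending to infinity, and by a theorem of Good \cite{Good} the
dimension $1/2$ cannot be exceeded within that class.

\section{Covering by residue classes to large moduli}\label{sec:cover}

The following is a variant of \cite[Proposition 1.2]{OpenAI}, which concerns the
translates of a set of integers of small diameter. A version for large shifts
was given by Radomskii \cite{Radomskii}. The weights and the strategy in this
section are those of \cite{OpenAI}. We need arbitrary residue classes, and we
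need to omit some primes, so we include a complete proof. Throughout, $x$ is
sufficiently large and
\[
Z:=\exp\Bigl(\frac{x}{20\log x}\Bigr),\qquad D:=e^{x/5}.
\]

\begin{prop}\label{prop:cover}
There is an absolute constant $\delta\in(0,1)$ with the following property. Let
$\cP$ consist of all but at most $x$ of the primes in $(x^3,Z]$, and let
$1\leq k\leq\delta x$. For each $p\in\cP$ let $r_{1,p},\ldots,r_{k,p}$ be
distinct residue classes modulo $p$. Then every set $I$ of at least $e^x$
consecutive integers contains an integer $t$ such that, for each
$h\in\{1,\ldots,k\}$, we have $t\equiv r_{h,p}\pmod p$ for some $p\in\cP$.
\end{prop}

The proof requires two lemmata. Let $\cD$ be the set of squarefree integers
$d\leq Z$ all of whose prime factors lie in $\cP$, including $d=1$, and put
\[
B:=\sum_{d\in\cD,\ d>1}\frac1{d\log d}.
\]

\begin{lem}\label{lem:B}
There is an absolute constant $b\in(0,1)$ such that $B\geq b$.
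\end{lem}

\begin{proof}
For $2\leq u\leq Z$ let $G(u):=\sum_{d\in\cD,\,d\leq u}1/d$. Every positive
integer up to $u$ is the product of an element of $\cD$, a square, and an
integer with no prime factor in $\cP$. By Mertens' theorem,
\[
\log u\leq G(u)\,\zeta(2)\prod_{p\leq Z,\ p\notin\cP}\Bigl(1-\frac1p\Bigr)^{-1}
\leq C\,G(u)\log x
\]
with an absolute constant $C\geq1$. Hence $G(u)-1\geq\log u/(2C\log x)$ for
$x^{2C}\leq u\leq Z$. Since $1/\log d\geq\int_d^Zdu/(u\log^2u)$, we obtain
\[
B\geq\int_{x^{2C}}^Z\frac{G(u)-1}{u\log^2u}\,du
\geq\frac1{2C\log x}\log\frac{\log Z}{2C\log x}=\frac{1+o(1)}{2C}.\qedhere
\]
\end{proof}

For $\bd=(d_1,\ldots,d_k)\in\cD^k$ write $|\bd|:=d_1\cdots d_k$. Let $\cT$ be
the set of those $\bd$ that have pairwise coprime entries and satisfy
$|\bd|\leq D$. For $\bd\in\cT$ we define
\[
\Psi_\bd(t):=\prod_{h=1}^k\prod_{p\mid d_h}\psi_{h,p}(t),\qquad
\psi_{h,p}(t):=\frac1p-\mathbf 1_{t\equiv r_{h,p}\ (\mathrm{mod}\ p)}.
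\]

\begin{lem}\label{lem:orth}
Let $k\leq x$, and let $c_\bd\in[-1,1]$ for $\bd\in\cT$. Then
\[
\frac1{\#I}\sum_{t\in I}\Bigl(\sum_{\bd\in\cT}c_\bd\Psi_\bd(t)\Bigr)^2
=\bigl(1+O(x^{-1})\bigr)\sum_{\bd\in\cT}\frac{c_\bd^2}{|\bd|}+O(e^{-x/15}).
\]
\end{lem}

\begin{proof}
We first average over a complete period. Each $\psi_{h,p}$ has mean zero. As the
classes $r_{h,p}$ are distinct, the mean of $\psi_{h,p}\psi_{h',p}$ is
$\mathbf 1_{h=h'}/p-1/p^2$. The $k\times k$ matrix $M_p$ with these entries has
its eigenvalues in $[(1-k/p)/p,\,1/p]$.

By the Chinese remainder theorem, $\Psi_\bd$ and $\Psi_{\bd'}$ are orthogonal
unless $|\bd|=|\bd'|$. A tuple with $|\bd|=m$ is an assignment of an index $h$
to each prime factor of $m$. So the Gram matrix of the functions $\Psi_\bd$ with
$|\bd|=m$ is a principal submatrix of $\bigotimes_{p\mid m}M_p$. The number
$\omega(m)$ of prime factors of $m$ is at most $x$, and $k/p\leq x^{-2}$. Hence
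the eigenvalues of this Gram matrix lie in $[(1-x^{-1})/m,\,1/m]$, which gives
the main term.

Each product $\Psi_\bd\Psi_{\bd'}$ is bounded by $1$ and has a period at most
$D^2$. Its average over $I$ therefore differs from its mean by at most
$2D^2e^{-x}$. All primes in $\cP$ exceed $k^3$, so at most
$k^{\omega(m)}\leq m^{1/3}$ tuples have $|\bd|=m$, and $\#\cT\leq D^{4/3}$. The
total error is at most $2D^{14/3}e^{-x}=2e^{-x/15}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Take $\delta:=b/20$. Define $\lambda(1):=1$, and $\lambda(d):=-1/(B\log d)$ for
$d\in\cD\setminus\{1\}$. By Lemma~\ref{lem:B}, $|\lambda|$ is bounded by $1$ and
non-increasing on $\cD$. Moreover,
\begin{equation}\label{eq:lambda}
\sum_{d\in\cD,\ d>1}\frac{|\lambda(d)|}d=1,\qquad
\sum_{d\in\cD}\frac{\lambda(d)^2\log d}{d}=\frac1B\leq\frac1b.
\end{equation}
Consequently, for $p\in\cP$,
\begin{equation}\label{eq:multiples}
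\sum_{d\in\cD,\ p\mid d}\frac{|\lambda(d)|}d
\leq\frac1p\sum_{d\in\cD}\frac{|\lambda(d)|}d=\frac2p.
\end{equation}

Put $V:=\sum_{d\in\cD}\lambda(d)^2/d\geq1$. Let $\xi_1,\ldots,\xi_k$ be
independent random elements of $\cD$, each equal to $d$ with probability
$\lambda(d)^2/(dV)$. For $d\leq Z$ we have
$d^{1/\log Z}\leq1+2\log d/\log Z$. So \eqref{eq:lambda} gives
\[
\Exp(\xi_1\cdots\xi_k)^{1/\log Z}\leq\exp\Bigl(\frac{2k}{b\log Z}\Bigr)\leq x^2.
\]
Since $(D/Z)^{1/\log Z}=x^4/e$, Markov's inequality yields
\begin{equation}\label{eq:tail}
\Prob(\xi_1\cdots\xi_k>D/Z)\leq ex^{-2}.
\end{equation}
By \eqref{eq:multiples}, the probability that two of the $\xi_h$ have a common
prime factor is at most $k^2\sum_{p>x^3}4p^{-2}\ll x^{-1}$. Thus
$(\xi_1,\ldots,\xi_k)\in\cT$ with probability $1-O(x^{-1})$.

Write $\lambda(\bd):=\lambda(d_1)\cdots\lambda(d_k)$, and let
$W:=\sum_{\bd\in\cT}\lambda(\bd)\Psi_\bd$. We have just shown that
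$\sum_{\bd\in\cT}\lambda(\bd)^2/|\bd|=(1-O(x^{-1}))V^k$. Hence, by
Lemma~\ref{lem:orth},
\begin{equation}\label{eq:lower}
\frac1{\#I}\sum_{t\in I}W(t)^2\geq\frac{V^k}2.
\end{equation}

We say that $t$ \emph{misses} $h$ if $t\not\equiv r_{h,p}\pmod p$ for all
$p\in\cP$. In that case $\prod_{p\mid d}\psi_{h,p}(t)=1/d$ for all $d\in\cD$.
Summing over $d_h$ first, we find that $W(t)=W_h(t)$, where
\[
W_h:=\sum_{\bd\in\cT,\ d_h=1}\lambda(\bd)\sigma(|\bd|)\Psi_\bd,\qquad
\sigma(m):=\sum_{\substack{d\in\cD,\ dm\leq D\\ \gcd(d,m)=1}}\frac{\lambda(d)}d.
\]
For $m\leq D$ the term $d=1$ occurs in $\sigma(m)$. By \eqref{eq:lambda},
$\sigma(m)$ is therefore the sum of $|\lambda(d)|/d$ over those $d\in\cD$ that
do not occur. In particular $0\leq\sigma(m)\leq1$. If $m=|\bd|\leq D/Z$, then
only the $d$ with $\gcd(d,m)>1$ are absent, and \eqref{eq:multiples} gives
$\sigma(m)\leq\sum_{p\mid m}2/p\leq2x^{-2}$. Now Lemma~\ref{lem:orth} and
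\eqref{eq:tail} show that
\begin{equation}\label{eq:upper}
\frac1{\#I}\sum_{t\in I}W_h(t)^2
\ll V^{k-1}\bigl(4x^{-4}+ex^{-2}\bigr)+e^{-x/15}\ll V^kx^{-2}.
\end{equation}

If every $t\in I$ missed some $h$, we would have $W^2\leq\sum_hW_h^2$ on $I$.
Then \eqref{eq:lower} and \eqref{eq:upper} would give $1\ll kx^{-2}\leq x^{-1}$,
which is false for large $x$.
\end{proof}

\section{Sifting the lattice points under a hyperbola}\label{sec:sift}

Proposition~\ref{prop:cover} can handle only $\delta x$ pairs $(i,j)$. The next
lemma removes all the others by means of the primes up to $x$. The division of
these primes into three ranges follows Erd\H{o}s and Rankin.

\begin{lem}\label{lem:sift}
Let $x$ be sufficiently large, and let $x\leq L\leq x(\log x)^2$. There are
non-zero residue classes $r_\ell$ modulo $\ell$, for $\ell\leq x$, such that the
number of $(i,j)\in\mathbb Z^2$ with
\begin{equation}\label{eq:survive}
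0<|ij|\leq L,\qquad ir_\ell+j\not\equiv0\pmod\ell\quad\text{for all }\ell\leq x
\end{equation}
is $\ll xL/f(x)$.
\end{lem}

\begin{proof}
Put
\[
w:=(\log x)^3,\qquad y:=\exp\Bigl(\frac{\log x\log_3x}{12\log_2x}\Bigr),
\]
so that $w<y<x$. We set $r_\ell:=1$ for $\ell\leq w$ and for $y<\ell\leq x$.

Consider a pair with $0<|ij|\leq L$ that is not removed by these primes. Let
$s:=|i+j|$ and $m:=\min\{|i|,|j|\}$. Then
\[
1\leq m\leq\sqrt L,\qquad s\leq2L/m<wx,
\]
and each value of $(m,s)$ comes from at most $8$ pairs. No prime in
$[2,w]\cup(y,x]$ divides $s$; in particular $s\neq0$. If $s$ has a prime factor
exceeding $x$, then the cofactor is less than $w$, and so equals $1$. This
leaves two cases.

(i) \emph{The number $s$ has no prime factor exceeding $y$.} We use Rankin's
trick with $\kappa:=12\log_2x/\log x$. Here $y^\kappa=\log_2x$, so convexity
gives $p^\kappa\leq1+\log_2x\cdot\log p/\log y$ for $p\leq y$. By Mertens'
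estimates, $\sum_{p\leq y}p^{\kappa-1}\leq2\log_2x+O(1)$. For $v\geq\sqrt x$,
the number of positive integers up to $v$ with no prime factor exceeding $y$ is
therefore at most
\[
v^{1-\kappa}\prod_{p\leq y}(1-p^{\kappa-1})^{-1}
\ll v\,x^{-\kappa/2}(\log x)^2=\frac v{(\log x)^4}.
\]
We take $v=2L/m$ and sum over $m\leq\sqrt L$. The number of pairs of this kind
is $\ll L(\log x)^{-3}\ll xL/f(x)$.

(ii) \emph{The number $s$ is a prime exceeding $x$.} Then
$m<2L/x\leq2(\log x)^2$. By Chebyshev's bound, the number of such pairs is
\[
\ll\sum_{m<2L/x}\frac L{m\log x}\ll\frac{L\log_2x}{\log x}.
\]
For $w<\ell\leq y$ choose $r_\ell$ independently and uniformly among the
non-zero classes. If $\ell\nmid ij$, then exactly one of these classes removes
the pair $(i,j)$. Since $ij$ has $O(\log x)$ prime factors, the pair survives
with probability at most
\[
\prod_{w<\ell\leq y,\ \ell\nmid ij}\Bigl(1-\frac1\ell\Bigr)
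\ll\frac{\log w}{\log y}\ll\frac{(\log_2x)^2}{\log x\log_3x}.
\]
So for some choice of the $r_\ell$ the number of survivors of this kind is
\[
\ll\frac{L(\log_2x)^3}{(\log x)^2\log_3x}=\frac{xL}{f(x)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Replacing $(i,j)$ by $(-i,-j)$, we need only consider pairs with $i\geq1$. Apply
Lemma~\ref{lem:sift} with $L:=c_0f(x)$, which lies in the permitted range for
large $x$. Let $\cS$ consist of $(1,0)$ and of all coprime pairs with $i\geq1$
that satisfy \eqref{eq:survive}. If $c_0$ is small enough, then
$\#\cS\leq\delta x$.

Let $Q:=\prod_{\ell\leq2x}\ell$, so that $Q\leq4^{2x}\leq e^{3x}/2$. Recall that
$q$ has no prime factor $\leq x$ and that $\gcd(q,q')=1$. By the Chinese
remainder theorem there is an integer $a_0$ with
\[
a_0q+q'\equiv r_\ell q\pmod\ell\quad(\ell\leq x),\qquad
a_0q+q'\not\equiv0\pmod\ell\quad(x<\ell\leq2x).
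\]
We take $a=a_0+Qt$ with $t\in\mathbb Z$. Then (i) holds because the classes
$r_\ell$ are non-zero. For $\ell\leq x$ we have
$iq^*+jq\equiv(ir_\ell+j)q\pmod\ell$, so (ii) holds for all pairs outside $\cS$.

Let $\cP$ be the set of primes in $(x^3,Z]$ that do not divide $q$. As
$q\leq x^x$, at most $x$ primes are omitted. Let $p\in\cP$ and $(i,j)\in\cS$.
The number $iq^*+jq$ is a linear polynomial in $t$, and its leading coefficient
$iQq$ is not divisible by $p$ since $i\leq L<x^3$. So it has exactly one root
modulo $p$. If $(i,j)$ and $(i',j')$ in $\cS$ give the same root, then
$p\mid ij'-i'j$. But $|ij'-i'j|\leq2L^2<x^3$, so $ij'=i'j$ and the two pairs
coincide.

An interval of length $e^{4x}$ contains $a_0+Qt$ for at least $e^x$ consecutive
values of $t$. By Proposition~\ref{prop:cover}, for one of these values each
number $iq^*+jq$ with $(i,j)\in\cS$ is divisible by a prime of $\cP$. Since
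$Z\leq e^x$, this proves (ii).
\end{proof}

\section{Continued fractions -- Proof of Theorem \ref{thm:main}}

For an irrational number $\alpha=[0;a_1,a_2,\ldots]$ we denote the convergents
by $u_k/q_k$, and we put $\theta_k:=|q_k\alpha-u_k|$. Thus $q_0=1$ and
$q_1=a_1$. We shall use the standard relations
\begin{equation}\label{eq:cf}
q_{k+1}=a_{k+1}q_k+q_{k-1},\qquad\theta_{k-1}>a_{k+1}\theta_k,\qquad
\frac1{2q_{k+1}}<\theta_k<\frac1{q_{k+1}}.
\end{equation}
First we locate the good approximations to $\alpha$ under a hyperbola.

\begin{lem}\label{lem:hyperbola}
Let $n\geq1$, let $m$ be the integer nearest to $n\alpha$, and suppose that
$\gcd(n,m)=1$ and
\begin{equation}\label{eq:range}
q_kq_{k+1}\leq\frac n{\|n\alpha\|}<q_{k+1}q_{k+2}.
\end{equation}
Then $n=iq_{k+1}+jq_k$ with coprime integers $i,j$ that satisfy
\[
|i|\leq\frac{2n}{q_{k+1}},\qquad|ij|\leq4n\|n\alpha\|.
\]
\end{lem}

\begin{proof}
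The vectors $(q_{k+1},u_{k+1})$ and $(q_k,u_k)$ form a basis of $\mathbb Z^2$.
Let $i,j$ be the coordinates of the primitive vector $(n,m)$ in this basis. They
are coprime, and by \eqref{eq:cf} and \eqref{eq:range},
\begin{align*}
|i|&=|nu_k-mq_k|\leq q_k\|n\alpha\|+n\theta_k\leq2n/q_{k+1},\\
|j|&=|nu_{k+1}-mq_{k+1}|\leq q_{k+1}\|n\alpha\|+n\theta_{k+1}
\leq2q_{k+1}\|n\alpha\|.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The second assertion follows from the first on letting $\eta\to0$. We fix
$\eta$ and proceed in three steps.

(i) \emph{The construction.} Let $a_1=q_1$ be a prime that is sufficiently large
in terms of $\eta$, and put
\[
x_k:=\tfrac14\eta^2\log q_k\qquad(k\geq1).
\]
Suppose that $a_1,\ldots,a_k$ have been chosen so that $q_k$ has no prime factor
$\leq x_k$; this is the case for $k=1$. Since $q_k\geq q_1$ is large, we have
$x_k\geq x_0$ and $q_k\leq x_k^{x_k}$. So Theorem~\ref{thm:forms} applies with
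$x=x_k$, $q=q_k$ and $q'=q_{k-1}$.

The interval $[q_k^\eta,2q_k^\eta)$ contains $\lfloor q_k^{\eta-\eta^2}\rfloor$
disjoint intervals of length $e^{4x_k}=q_k^{\eta^2}$. In each of them we fix one
integer $a$ as in Theorem~\ref{thm:forms}, and we allow $a_{k+1}$ to be any of
these integers. Then $q_{k+1}=q^*$ and
\begin{equation}\label{eq:growth}
q_{k+1}\leq3q_k^{1+\eta}\leq q_k^2.
\end{equation}
Hence $x_{k+1}\leq2x_k$, so $q_{k+1}$ has no prime factor $\leq x_{k+1}$ and the
construction continues.

Let $K$ be the set of all $\alpha$ obtained in this way. Each $\alpha\in K$ has
irrationality exponent $2+\limsup(\log a_{k+1}/\log q_k)=2+\eta$. Also $q_k$ is
composite for $k\geq2$, by Theorem~\ref{thm:forms}(ii) with $(i,j)=(1,0)$.

(ii) \emph{The lower bound.} Let $\alpha\in K$, and let $p$ be a large prime.
The integer nearest to $p\alpha$ lies strictly between $0$ and $p$, so it is
coprime to $p$. There is an index $k\geq2$ for which \eqref{eq:range} holds with
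$n=p$. Write $p=iq_{k+1}+jq_k$ as in Lemma~\ref{lem:hyperbola}.

If $i=0$, then $p=q_k$, which is composite. So $i\neq0$, and
$p\geq q_{k+1}/2>e^{x_k}$. Thus $iq_{k+1}+jq_k$ has no prime factor
$\leq e^{x_k}$, and Theorem~\ref{thm:forms}(ii) forces
\[
4p\|p\alpha\|\geq|ij|>c_0f(x_k).
\]
By \eqref{eq:range} and \eqref{eq:growth} we have
$p<q_{k+1}q_{k+2}\leq q_k^6$, and so $x_k\geq\eta^2(\log p)/24$. The function
$f$ is eventually increasing, and $f(\gamma x)\sim\gamma f(x)$ for fixed
$\gamma>0$. This proves \eqref{eq:main} with $c=c_0/96$.

(iii) \emph{The dimension.} Let $\mu$ be the probability measure on $K$ that
gives equal weight to the allowed values of $a_{k+1}$ at every step. Since $q_1$
is large, the number of these values is
\[
\lfloor q_k^{\eta-\eta^2}\rfloor\geq(3q_k^\eta)^{1-2\eta}
\geq(q_{k+1}/q_k)^{1-2\eta}.
\]
For $\alpha\in K$ let $J_k$ be the interval of numbers that share the first $k$
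partial quotients with $\alpha$. It follows that
$\mu(J_k)\leq(q_1/q_k)^{1-2\eta}$.

The endpoints of $J_k$ are $u_k/q_k$ and $(u_k+u_{k-1})/(q_k+q_{k-1})$. Their
distances from $\alpha$ are $\theta_k/q_k$ and
$(\theta_{k-1}-\theta_k)/(q_k+q_{k-1})$. As $a_{k+1}\geq2$, we see from
\eqref{eq:cf} that both distances exceed $\rho_k:=1/(4q_kq_{k+1})$.

Given a small $\rho>0$, choose $k$ with $\rho_{k+1}<\rho\leq\rho_k$. Then
$[\alpha-\rho,\alpha+\rho]\subseteq J_k$. By \eqref{eq:growth},
$\rho^{-1}<4q_{k+2}^2\ll q_k^{2(1+\eta)^2}$. Therefore
\[
\mu([\alpha-\rho,\alpha+\rho])\ll_{q_1}\rho^{(1-2\eta)/(2(1+\eta)^2)},
\]
uniformly for $\alpha\in K$. The mass distribution principle
\cite[Chapter 4]{Falconer} now shows that $K$ has Hausdorff dimension at least
$(1-2\eta)/(2(1+\eta)^2)$.
\end{proof}

\end{document}
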